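\documentclass[oneside, letterpaper]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{co}[tm]{Corollary}
\newtheorem{conj}[tm]{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}
\theoremstyle{remark}
\newtheorem{construction}[tm]{Construction}

\newcommand{\Aone}{{\mathbb{A}^{\!1}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\HA}{\mathrm{H}^{\Aone}}
\newcommand{\KMW}{\mathrm{K}^{\mathrm{MW}}}
\newcommand{\Spt}{\mathbf{Spt}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator*{\colim}{colim}

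\begin{document}

\title{The Failure of Morel's Vanishing Conjecture for $\Aone$--Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F42. Secondary 55S10, 19D45.}

\begin{abstract}
Morel conjectured that the $\Aone$-homology sheaves of a smooth quasi-projective variety of dimension $d$ vanish above degree $2d$, and above degree $d$ if the variety is affine. We disprove this over every perfect field:
$$\tilde{\rH}^{\Aone}_n(\Gm^{\wedge q})\neq 0 \qquad\text{for all } q\geq 1 \text{ and } n\geq 2.$$
We also show that a smooth proper variety has $\Aone$-homology in only finitely many degrees if and only if it contains no rational curve over the algebraic closure of the ground field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The homology of a finite complex vanishes above its dimension. For a smooth complex variety of dimension $d$, it vanishes above degree $2d$, and above degree $d$ when the variety is affine. Homotopy groups behave in the opposite way: Serre showed that a simply connected finite complex with nonzero reduced mod $2$ homology has infinitely many nonzero homotopy groups \cite{Serre}.

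Let $k$ be a perfect field. The counterparts of the homology groups in $\Aone$-algebraic topology are the sheaves $\HA_n(X)$, the homology sheaves of the $\Aone$-localization of the free abelian sheaf on $X$ \cite[Section 6.2]{Morel12}. They are the target of the $\Aone$ Hurewicz map. Morel proved that they vanish for $n<0$ and that $\tilde{\rH}^{\Aone}_0(\Gm^{\wedge q})$ is the Milnor--Witt $K$-theory sheaf $\KMW_q$ for $q\geq 1$. He proposed that the classical upper bounds hold as well.

\begin{conj}[Morel, {\cite[Conjecture 6.34]{Morel12}}]\label{conj}
Let $X$ be a smooth quasi-projective variety of dimension $d$. Then $\HA_n(X)=0$ for $n>2d$. If $X$ is affine, then $\HA_n(X)=0$ for $n>d$.
\end{conj}

In particular, the homology of $\Gm^{\wedge q}$ should vanish above degree $q$, a statement which Morel presents as a strengthening of the Beilinson--Soul\'e vanishing conjecture. We show that both parts of Conjecture \ref{conj} fail, already for curves.

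\begin{tm}\label{tm:spheres}
Let $k$ be a perfect field and let $q\geq 1$. Then $\tilde{\rH}^{\Aone}_n(\Gm^{\wedge q})\neq 0$ for every $n\geq 2$. In particular $\HA_n(\Gm)\neq 0$ for every $n\geq 2$, and $\HA_n(\PP^1)\neq 0$ for every $n\geq 3$.
\end{tm}

For proper varieties we can say exactly when a bound exists. A \emph{rational curve} in a variety is a nonconstant morphism from $\PP^1$.

\begin{tm}\label{tm:proper}
Let $X$ be a smooth proper variety over a perfect field $k$.
\begin{itemize}
\item If $X_{\bar k}$ contains no rational curve, then $\HA_n(X)=0$ for all $n>0$.
\item If $X_{\bar k}$ contains a rational curve, then for every prime $p$ there are infinitely many $n$ with $\HA_n(X;\F_p)\neq 0$. Consequently $\HA_n(X)\neq 0$ for infinitely many $n$.
\end{itemize}
\end{tm}

A smooth projective variety therefore satisfies Conjecture \ref{conj} if and only if it has no rational curves over $\bar k$. The first half of Theorem \ref{tm:proper} is an easy application of known facts about birational sheaves; compare \cite{AH}. The second half comes from a dichotomy of the kind found by Serre. To state it, write $\mathbf{M}_{-1}$ for the contraction of a sheaf $\mathbf{M}$, that is, the kernel of the map $\mathbf{M}(\Gm\times -)\to \mathbf{M}(-)$ given by evaluation at $1$.

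\begin{tm}\label{tm:dichotomy}
Let $k$ be algebraically closed, let $p$ be any prime, and let $E$ be a bounded below motivic $S^1$-spectrum over $k$. The sheaves $\HA_n(E;\F_p)_{-1}$ are either zero for all $n$ or nonzero for infinitely many $n$.
\end{tm}

The prime $p$ may equal the characteristic of $k$. All of our nonvanishing results are detected with finite coefficients. They say nothing about Conjecture \ref{conj} with rational coefficients, or about the Beilinson--Soul\'e conjecture.

We know of no earlier counterexample to Conjecture \ref{conj}. The closest computations concern the $\PP^1$-stable category. Over $\mathbb{C}$, the topological Hopf map annihilates $\eta^3$, where $\eta$ is the motivic Hopf map; this is the relation $\tau\eta^4=0$ seen in \cite{DI}, and it is a stable counterpart of the case $n=2$ of Theorem \ref{tm:spheres}. The suspension theorem of Asok, Bachmann and Hopkins \cite{ABH} compares $\Gm^{\wedge q}$ with its $\PP^1$-stabilization in degrees up to roughly $q$, whereas the conjecture concerns the degrees above $q$. We do not use $\PP^1$-stable results.

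Our use of twist classes follows the proof of the simplicial EHP sequence by Wickelgren and Williams \cite{WW}. They suspend with respect to $S^1$ only, split the James construction into smash powers of a motivic sphere, and compute the maps between these smash powers in Milnor--Witt $K$-theory, where a permutation of the factors acts through its sign. Smash powers also appear in our study of an abelian counterpart of the James construction, the Eilenberg--Mac Lane spectrum of the sheaf $\Gm$.

Here is an outline of the argument. Suppose $k$ is algebraically closed. Given $E$, let $A_w$ be the spectrum of maps from $\Gm^{\wedge w}$ to $E$. This is an ordinary spectrum, and its ordinary homology is computed by the $w$-fold contraction of the $\Aone$-homology of $E$. If the latter is bounded, then all the $A_w$ have homology in one fixed interval of degrees. Steenrod operations of large degree must then vanish on all of them, and we show that they do not.

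For Theorem \ref{tm:spheres}, the point is that the twist of $\Gm\wedge\Gm$ is $-1$, so that $2\eta=0$, although no power of $\eta$ is zero. It follows that $\eta^j$ extends over the $j$-fold smash power of the mod $2$ Moore spectrum, and the bottom class of that spectrum supports $\Sq^j$. This gives homology in even degrees. Odd degrees need one more operation, which we obtain from the triviality of even permutations. The use of the Cartan formula here is the classical one from the study of orders of identity maps, as in \cite{Toda}. The extra operation is modeled on Mahowald's description of $H\F_2$ as a Thom spectrum \cite{Mahowald}.

For a general $E$, such as $\Sigma^\infty\PP^2$, powers of $\eta$ are not enough. Instead we show that the fiber of $\Sigma^\infty \Gm\to H\Gm$ is built from the smash powers $\Gm^{\wedge m}$ with $m\geq 2$, in the spirit of Mac Lane's resolution of an abelian group \cite{MacLane}. Every element of a positive stable stem therefore acts on $\Gm$ through these higher smash powers. This is an elementary relative of the fact that slices are Eilenberg--Mac Lane objects; see \cite{Voevodsky} and, for $S^1$-spectra, \cite{Levine}. We apply it to the element detected by the first reduced power. Iteration produces spectra whose homology is confined to a range growing at one rate, but which support Steenrod operations whose degrees grow at a strictly larger rate. This is the contradiction that proves Theorem \ref{tm:dichotomy}.

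\subsection{Remark on the field}\label{ss:field}
The field $k$ is perfect throughout, so that Morel's theorems apply. The extension $\bar k/k$ is then a filtered colimit of \'etale extensions, and base change along it commutes with $\Aone$-localization and with homotopy sheaves \cite[Appendix A]{Hoyois}. Thus $\HA_n(X_{\bar k})$ is the pullback of $\HA_n(X)$, and likewise with finite coefficients. It is enough to prove nonvanishing statements over $\bar k$. In Sections \ref{sec:twist} through \ref{sec:dichotomy}, the field $k$ is algebraically closed.

\subsection{Organization}
Theorem \ref{tm:proper} is proved in Section \ref{sec:varieties}, where we also treat all smooth curves. It rests on Theorem \ref{tm:dichotomy}, which is proved in Section \ref{sec:dichotomy} using the cell structure constructed in Section \ref{sec:splitting}. Theorem \ref{tm:spheres} is proved in Section \ref{sec:spheres}, independently of the later sections. Section \ref{sec:twist} contains the facts we need about the Hopf map and twist classes, and Section \ref{sec:overview} fixes notation.

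\section{Overview of $S^1$-stable $\Aone$ homotopy theory}\label{sec:overview}

\subsection{Spectra}
Let $\Spt(k)$ be the stable $\infty$-category of $\Aone$-invariant Nisnevich sheaves of spectra on smooth $k$-schemes. Its objects are the motivic $S^1$-spectra; $\Gm$ is not inverted. It is symmetric monoidal under the smash product, ordinary spectra act on it, and the objects $\Sigma^\infty X_+$ are compact. We write $E[i]$ for the $i$-fold suspension, $\pi_nE$ for the homotopy sheaves, $\map(Y,E)$ for the mapping spectrum, and $[Y,E]$ for its $\pi_0$. We call $E$ \emph{connective} if $\pi_nE=0$ for $n<0$, and \emph{bounded below} if some suspension of it is connective. Set
$$G=\Sigma^\infty(\Gm,1),\qquad G^w=G^{\wedge w}.$$
The $w$-fold contraction of a sheaf $\mathbf{M}$ is denoted $\mathbf{M}_{-w}$.

The following results are due to Morel \cite{Morel04, Morel05, Morel12}. For the last one see \cite[Lemma 3.43 and Section 6.3]{Morel12}, or the summary in \cite[Section 4]{WW}.

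\begin{tm}[Morel]\label{tm:morel}
Let $k$ be a perfect field.
\begin{enumerate}
\item The objects $\Sigma^\infty X_+$ and $G^w$ are connective. Connective objects are closed under colimits and extensions.
\item The sheaves $\pi_nE$ are strictly $\Aone$-invariant. Such a sheaf is zero if its sections over every finitely generated extension of $k$ are zero.
\item The $n$th homotopy sheaf of the internal mapping object from $G^w$ to $E$ is $(\pi_nE)_{-w}$. In particular, $[G^w[n],E]=(\pi_nE)_{-w}(k)$.
\item For $b\geq 1$ we have $\pi_0G^b=\KMW_b$ and $[G^a,G^b]=\KMW_{b-a}(k)$. Composition and smash product correspond to multiplication, up to powers of $\epsilon=-\langle -1\rangle$. The transposition of two factors of $G^b$ is $\epsilon$.
\end{enumerate}
\end{tm}

\subsection{Homology}
For $R=\Z$ or $\F_p$, put
$$\HA_n(E;R)=\pi_n(E\wedge HR).$$
For $E=\Sigma^\infty X_+$ this is Morel's $\Aone$-homology. Indeed, presheaves of chain complexes are the same as presheaves of $H\Z$-modules. The forgetful functor to presheaves of spectra preserves local objects and local equivalences, so it commutes with localization.

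\begin{construction}\label{cons:B}
Fix $E\in\Spt(k)$ and a finitely generated extension $F/k$, and choose a smooth variety $U$ with function field $F$. For a compact object $Y$ of $\Spt(k)$, define an ordinary spectrum
$$B(Y)=\colim_{V\subseteq U}\map(Y\wedge \Sigma^\infty V_+,E),$$
where $V$ runs over the dense open subsets of $U$. When $F=k$ this is $\map(Y,E)$. The functor $B$ is contravariant and exact. If $C$ is a finite spectrum with dual $DC$, then $B(DC\wedge Y)=C\wedge B(Y)$.
\end{construction}

\begin{lm}\label{lm:sections}
There are isomorphisms $\pi_nB(G^w)\cong(\pi_nE)_{-w}(F)$ and
$$\rH_n(B(G^w);R)\cong \HA_n(E;R)_{-w}(F).$$
\end{lm}

\begin{proof}
The first is Theorem \ref{tm:morel}(3). By compactness, $B(G^w)$ is an exact functor of $E$ that preserves colimits, so it commutes with smashing with $HR$. The second isomorphism is then the first one for $E\wedge HR$.
\end{proof}

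\begin{df}
A \emph{cell of weight $m$ and dimension $i$} is an object $G^m[i]$. A \emph{finite cell object} is an object with a finite filtration whose layers are cells.
\end{df}

A smash product of finite cell objects is a finite cell object, in which weights and dimensions add. Since $B(G^m[-i])=\Sigma^iB(G^m)$, we have the following estimate.

\begin{lm}\label{lm:range}
Let $B$ be an exact contravariant functor from compact objects of $\Spt(k)$ to spectra. Suppose $\rH_*(B(G^m);\F_p)$ is concentrated in degrees $[c,N]$ for all $m\geq w$. If the cells of a finite cell object $Y$ have weights at least $w$ and dimensions in $[-e',-e]$, then $\rH_*(B(Y);\F_p)$ is concentrated in degrees $[c+e,N+e']$. \qed
\end{lm}

\subsection{Steenrod operations}
A \emph{pointed} finite spectrum will mean a connective finite spectrum $C$ with a map $S\to C$ from the sphere that induces an isomorphism on $\rH_0(-;\F_p)$. We write $1\in\rH^0(C;\F_p)$ for the class that restricts to the unit.

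\begin{lm}\label{lm:cartan}
Let $C$ be a pointed finite spectrum, and let $A$ be a spectrum whose mod $p$ homology vanishes below degree $c$. Let $f:C\wedge A\to A'$ be a map, let $x\in \rH^c(A';\F_p)$, and let $x_0$ be the restriction of $x$ to $S\wedge A=A$. Then $f^*x=1\otimes x_0$. Let $\theta$ be a reduced power $P^j$ if $p$ is odd, or a square $\Sq^j$ if $p=2$. If $\theta(1)\neq0$ and $x_0\neq 0$, then $\theta(x)\neq 0$.
\end{lm}

\begin{proof}
The K\"unneth formula gives $\rH^c(C\wedge A)=\rH^0(C)\otimes \rH^c(A)$, which proves the first claim. By the Cartan formula, the component of $f^*\theta(x)$ in $\rH^*(C)\otimes\rH^c(A)$ is $\theta(1)\otimes x_0$.
\end{proof}

\section{The Hopf map and twist classes}\label{sec:twist}

From now until Section \ref{sec:varieties}, the field $k$ is algebraically closed.

\begin{lm}\label{lm:maps}
Let $a,b\geq 1$.
\begin{enumerate}
\item If $a>b$, then $[G^a,G^b]=\Z/2$. Write $\eta^{a-b}$ for the nonzero element. Composites of such elements are nonzero, as are their smash products with each other and with $G$.
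\item If $a<b$, then $[G^a,G^b]$ is divisible.
\item Even permutations of the factors of $G^b$ are homotopic to the identity.
\end{enumerate}
\end{lm}

\begin{proof}
Use Theorem \ref{tm:morel}(4). Here $\langle -1\rangle=1$ and $\epsilon=-1$, which gives (3). For $j>0$, the group $\KMW_{-j}(k)$ is the Witt group $\mathrm{W}(k)=\Z/2$, generated by $\eta^j$. This gives (1). The group $\KMW_j(k)$ is generated by products of symbols $[u]$, and $[u^n]=n[u]$ because $\langle-1\rangle=1$; see \cite[Section 3.1]{Morel12}. As $k^\times$ is divisible, (2) follows.
\end{proof}

Let $Z$ be the cofiber of $\eta:G^2\to G$.

\begin{lm}\label{lm:Z}
The map $\eta^2\wedge Z:G^4\wedge Z\to G^2\wedge Z$ is null.
\end{lm}

\begin{proof}
For $a\geq 1$, smashing the definition of $Z$ with $G^a$ gives a cofiber sequence
$$G^{a+2}\xrightarrow{\ \eta\ }G^{a+1}\xrightarrow{\ i_a\ }G^a\wedge Z\xrightarrow{\ r_a\ }G^{a+2}[1].$$
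Let $f_a=\eta\wedge Z:G^{a+1}\wedge Z\to G^a\wedge Z$. By Lemma \ref{lm:maps}(1),
$$f_a\circ i_{a+1}=i_a\circ\eta=0,\qquad r_a\circ f_a=\eta[1]\circ r_{a+1}=0.$$
The second equation shows that $f_3$ factors through $i_3$. The first then shows that $f_2\circ f_3=0$.
\end{proof}

In the rest of this section $p=2$.

\begin{df}
A pointed finite spectrum $C$ \emph{carries $\eta^a$} if $\eta^a:G^{1+a}\to G$ extends along $S\to C$ to a map $C\wedge G^{1+a}\to G$.
\end{df}

Let $M$ be the mod $2$ Moore spectrum, with cells in dimensions $0$ and $1$. Let $\sigma$ be the twist of $M\wedge M$, and let $T$ be the cofiber of $1-\sigma:M\wedge M\to M\wedge M$. Both $M$ and $T$ are pointed by their bottom cells.

\begin{pr}\label{pr:carry}
\leavevmode
\begin{enumerate}
\item If $C$ carries $\eta^a$ and $C'$ carries $\eta^b$, then $C\wedge C'$ carries $\eta^{a+b}$.
\item The spectrum $M^{\wedge j}$ carries $\eta^j$.
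\item The spectrum $T$ carries $\eta^7$.
\end{enumerate}
\end{pr}

\begin{proof}
For (1), smash the extension $C'\wedge G^{1+b}\to G$ with $C\wedge G^a$, and compose with the extension $C\wedge G^{1+a}\to G$. Since $2\eta=0$, the spectrum $M$ carries $\eta$, so (2) follows from (1).

For (3), extend $\eta^2:G^4\to G^2$ to a map $g:M\wedge G^4\to G^2$. The map
$$g\wedge g:M\wedge M\wedge G^8\to G^4$$
commutes with the twists of its source and target. The twist of the source is $\sigma$ smashed with a permutation of $G^8$ that interchanges two blocks of four factors. The twist of the target interchanges two blocks of two factors. Both permutations are even, so Lemma \ref{lm:maps}(3) gives $(g\wedge g)\circ(\sigma\wedge G^8)\simeq g\wedge g$. Thus $g\wedge g$ extends to $T\wedge G^8\to G^4$. This map restricts to $\eta^4$ on the bottom cell. Now compose with $\eta^3:G^4\to G$.
\end{proof}

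\section{The homology of spheres}\label{sec:spheres}

Cohomology in this section has coefficients in $\F_2$.

\begin{lm}\label{lm:T}
In $\rH^*(T)$ we have $\Sq^3(1)\neq0$ and $\Sq^2\Sq^1(1)=0$.
\end{lm}

\begin{proof}
The spectrum $T$ is the homotopy orbit spectrum of $\Z$ acting on $M\wedge M$ through $\Sigma_2$. It therefore maps to the extended power $D_2M=(M\wedge M)_{h\Sigma_2}$. Let $m_0,m_1$ be the basis of $\rH^*(M)$, with $\Sq^1m_0=m_1$. In $\rH^*(D_2M)$, write $\St(z)$ for the external square of $z$, write $\Tr$ for the transfer from $M\wedge M$, and let $u$ generate $\rH^1(B\Sigma_2)$. The standard formulas for Steenrod operations on an extended power, dual to the Nishida relations \cite{BMMS}, give
$$\Sq^1\St(m_0)=\Tr(m_0\otimes m_1),\qquad \Sq^2\St(m_0)=\St(m_1),\qquad \Sq^1\St(m_1)=u\,\St(m_1).$$
The class $\St(m_0)$ restricts to $1\in \rH^0(T)$. The class $\Sq^3\St(m_0)=u\,\St(m_1)$ restricts to the generator of $\rH^3(T)=\rH^1(\Z;\rH^2(M\wedge M))$. Finally $\Sq^2\Sq^1\St(m_0)=\Tr(\Sq^2(m_0\otimes m_1))$, which vanishes because $\rH^3(M\wedge M)=0$.
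\end{proof}

\begin{lm}\label{lm:bockstein}
For every $n\geq 2$ there are a pointed finite spectrum $C$ carrying a positive power of $\eta$, and a Steenrod operation $\theta$ of degree $n$, such that $\Sq^1\theta(1)\neq 0$ in $\rH^*(C)$.
\end{lm}

\begin{proof}
Let $t_j$ be the top class of $M^{\wedge j}$. The Cartan formula gives $\Sq^j(1)=t_j$ and $\Sq^{j-1}\Sq^1(1)=j\,t_j$.

If $n$ is even, take $C=M^{\wedge(n+1)}$ and $\theta=\Sq^n$. Then $\Sq^1\theta(1)=\Sq^{n+1}(1)\neq0$.

If $n$ is odd, put $j=n-2$, and take $C=T\wedge M^{\wedge j}$ and $\theta=\Sq^{n-1}\Sq^1$. Then $\Sq^1\theta=\Sq^n\Sq^1$ has degree $3+j$, which is the top degree of $C$. Hence
$$\Sq^n\Sq^1(1\otimes1)=\Sq^2\Sq^1(1)\otimes\Sq^j(1)+\Sq^3(1)\otimes \Sq^{j-1}\Sq^1(1).$$
Since $j$ is odd, Lemma \ref{lm:T} shows that this is $\Sq^3(1)\otimes t_j\neq0$.

In both cases $C$ carries a positive power of $\eta$, by Proposition \ref{pr:carry}.
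\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:spheres}]
By Section \ref{ss:field} we may assume $k$ is algebraically closed. Choose $C$ and $\theta$ as in Lemma \ref{lm:bockstein}, with $C$ carrying $\eta^a$. Put $A=\map(G^{q+a},G^q)$. This is a connective spectrum with $\pi_0A=\Z/2$, generated by $\eta^a$. Let $x$ be the nonzero element of $\rH^0(A)$.

Smashing the extension $C\wedge G^{1+a}\to G$ with $G^{q-1}$ and taking the adjoint gives a map $C\to A$ which is $\eta^a$ on the bottom cell. It pulls $x$ back to $1$. Therefore $\Sq^1\theta(x)\neq 0$. The Bockstein $\rH_{n+1}(A;\F_2)\to\rH_n(A;\F_2)$ is then nonzero, so $\rH_n(A;\Z)$ contains an element of order $2$. By Lemma \ref{lm:sections},
$$\rH_n(A;\Z)=\tilde{\rH}^{\Aone}_n(\Gm^{\wedge q})_{-(q+a)}(k),$$
so $\tilde{\rH}^{\Aone}_n(\Gm^{\wedge q})\neq0$. The statement about $\PP^1$ follows from the equivalence $\PP^1\simeq S^1\wedge\Gm$.
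\end{proof}

\section{Splitting the Eilenberg--Mac Lane spectrum of $\Gm$}\label{sec:splitting}

The sheaf $\Gm$ is strictly $\Aone$-invariant, so its Eilenberg--Mac Lane spectrum $H\Gm$ is an object of $\Spt(k)$. Its contractions are $(\Gm)_{-1}=\Z$ and $(\Gm)_{-m}=0$ for $m\geq 2$. Define $\Phi$ by the fiber sequence
$$\Phi\xrightarrow{\ a\ }G\longrightarrow H\Gm,$$
where the second map is adjoint to the identity of $\Gm$. That map is surjective on $\pi_0$, so $\Phi$ is connective. Let $\mathcal{C}$ be the smallest stable subcategory of $\Spt(k)$ that is closed under colimits and contains $G^m$ for all $m\geq2$.

\begin{pr}\label{pr:splitting}
The object $\Phi$ belongs to $\mathcal{C}$.
\end{pr}

\begin{proof}
Choose models for the simplicial spheres $S^n$ with finitely many simplices in each degree. The $n$th space of $H\Gm$ is the simplicial abelian sheaf $K_n=\Gm\otimes\tilde\Z[S^n]$. In simplicial degree $l$ it is the product $\Gm^I$, where $I$ is the set of $l$-simplices of $S^n$ other than the basepoint. The map $G\to H\Gm$ is the colimit of the $n$-fold desuspensions of the maps
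\begin{equation}\label{eq:Kn}
\Sigma^\infty(S^n\wedge\Gm)\longrightarrow\Sigma^\infty K_n.
\end{equation}
In simplicial degree $l$, the map $S^n\wedge\Gm\to K_n$ is the inclusion of the wedge $\bigvee_I\Gm$ in the product $\Gm^I$. A product splits stably as the sum of the smash products of its factors, indexed by the nonempty subsets of $I$. The stable cofiber of this inclusion is therefore
$$\bigoplus_{J\subseteq I,\ |J|\geq2}G^{|J|},$$
which lies in $\mathcal{C}$. The cofiber of \eqref{eq:Kn} is a geometric realization of such objects, so it lies in $\mathcal{C}$. Hence so does the cofiber $\Phi[1]$ of $G\to H\Gm$.
\end{proof}

\begin{lm}\label{lm:cells}
The object $\Phi$ is the colimit of a sequence $\Phi_0\to\Phi_1\to\cdots$ with the following properties. First, $\Phi_0=G^2$ and the restriction of $a$ to $\Phi_0$ is $\eta$. Second, for $i\geq1$ the cofiber $\Phi_i/\Phi_{i-1}$ is a sum of cells of dimension $i$ and weights at least $2$.
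\end{lm}

\begin{proof}
We construct maps $\Phi_i\to\Phi$ whose cofibers $Q_i$ satisfy
\begin{equation}\label{eq:Q}
[G^m[j],Q_i]=0\qquad\text{for all } m\geq2 \text{ and } j\leq i.
\end{equation}
For $m\geq2$ we have $\map(G^m,H\Gm)=0$, so $\map(G^m,\Phi)=\map(G^m,G)$. Thus $\eta$ lifts to a map $\Phi_0=G^2\to\Phi$. By Lemma \ref{lm:maps}(1), this map is surjective on $[G^m,-]$ for every $m\geq 2$. As $G^2$ and $\Phi$ are connective, \eqref{eq:Q} holds for $i=0$.

Given $Q_{i-1}$, choose a sum $L_i$ of cells of dimension $i$ and weights at least $2$, with a map $L_i\to Q_{i-1}$ that is surjective on $[G^m[i],-]$ for every $m\geq2$. Let $Q_i$ be its cofiber, and let $\Phi_i$ be the fiber of $\Phi\to Q_i$. Then $\Phi_i/\Phi_{i-1}=L_i$. We have $[G^m[j],L_i]=0$ for $j<i$ by Theorem \ref{tm:morel}, so \eqref{eq:Q} holds.

The object $Q=\colim Q_i$ lies in $\mathcal{C}$ by Proposition \ref{pr:splitting}. By compactness, $\map(G^m,Q)=0$ for all $m\geq2$. Therefore $Q=0$.
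\end{proof}

\begin{pr}\label{pr:factor}
Let $s\geq1$, and let $\gamma$ be an element of the $s$th stable homotopy group of the ordinary sphere spectrum. Then $\gamma\wedge G$ factors as
$$G[s]\xrightarrow{\ \vartheta\ }\Psi\xrightarrow{\ a\ }G,$$
where $\Psi$ is a finite cell object, filtered by dimension, with the following properties. Its first cell is $G^2$, and $a$ restricts to $\eta$ on this cell. Its other cells have weights at least $2$ and dimensions in $[1,s]$.
\end{pr}

\begin{proof}
Since $[G[s],H\Gm]=0$, the map $\gamma\wedge G$ lifts to $\Phi$. The object $\Phi/\Phi_s$ is built from cells of dimension greater than $s$, so $[G[s],\Phi/\Phi_s]=0$, and the lift factors through $\Phi_s$. Because $G$ and all the cells are compact, it factors through a finite subcomplex $\Psi$ of $\Phi_s$. We may take $\Psi$ to contain $\Phi_0$.
\end{proof}

\section{The dichotomy}\label{sec:dichotomy}

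Fix a prime $p$. In this section ordinary homology and cohomology have coefficients in $\F_p$.

\subsection{Two auxiliary objects}
Put $d=2p-2$ and $s=d-1$. Let $\cP^j$ denote $P^j$ if $p$ is odd and $\Sq^{2j}$ if $p=2$; it has degree $jd$. Let $\gamma$ be the element of the $s$-stem detected by $\cP^1$. This is $\alpha_1$ if $p$ is odd, and the topological Hopf map if $p=2$. Let $C=S\cup_\gamma e^d$, pointed by its bottom cell. Then $\cP^j(1)\neq0$ in $\rH^*(C^{\wedge j})$ for every $j$.

Apply Proposition \ref{pr:factor} to $\gamma$, and let $P$ be the fiber of $\vartheta:G\to\Psi[-s]$. The dual $DC$ is the fiber of $\gamma:S\to S[-s]$, so we obtain a map of fiber sequences
$$\begin{array}{ccccc}
P&\xrightarrow{\ \rho\ }&G&\xrightarrow{\ \vartheta\ }&\Psi[-s]\\[2pt]
{\scriptstyle\lambda}\big\downarrow&&\big\|&&\big\downarrow{\scriptstyle a}\\[2pt]
DC\wedge G&\longrightarrow&G&\xrightarrow{\ \gamma\ }&G[-s].
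\end{array}$$
The object $P$ is a finite cell object, built from $\Psi[-d]$ and $G$. Its first cell is $G^2[-d]$, and its other cells have dimensions in $[-d+1,0]$. On the first cell, $\lambda$ is the composite of $\eta[-d]$ with the map $G[-d]\to DC\wedge G$.

The first cell of $P\wedge P$ is $G^4[-2d]$. Let $R$ be the cofiber of its inclusion. The cells of $R$ have dimensions in $[-2d+1,0]$. This gain of one dimension over $P\wedge P$ is what drives the proof.

\begin{lm}\label{lm:R}
For every $j\geq1$, the map $\lambda^{\wedge 2j}\wedge Z$ factors as
$$P^{\wedge2j}\wedge Z\longrightarrow R^{\wedge j}\wedge Z\longrightarrow (DC)^{\wedge2j}\wedge G^{2j}\wedge Z.$$
\end{lm}

\begin{proof}
On the first cell of $P\wedge P$, the map $\lambda\wedge\lambda$ factors through $\eta^2[-2d]$. By Lemma \ref{lm:Z}, it becomes null on that cell after smashing with $Z$. This gives the case $j=1$, with a map $\mu:R\wedge Z\to (DC)^{\wedge2}\wedge G^2\wedge Z$. In general, apply $\mu$ to each factor of $R^{\wedge j}$ in turn, using the same copy of $Z$ each time.
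\end{proof}

\begin{lm}\label{lm:bottom}
Let $B$ be an exact contravariant functor from compact objects of $\Spt(k)$ to spectra. Suppose that $\rH_i(B(G^m))=0$ for all $i<c$ and $m\geq w$. Then for every $j\geq1$ the map
$$\rH_c\big(B(G^j\wedge G^w)\big)\longrightarrow \rH_c\big(B(P^{\wedge j}\wedge G^w)\big)$$
induced by $\rho^{\wedge j}$ is injective.
\end{lm}

\begin{proof}
We replace one factor $G$ by $P$ at a time. It suffices to show that $B(G\wedge Y)\to B(P\wedge Y)$ is injective on $\rH_c$ whenever $Y$ is a finite cell object whose cells have weights at least $w$ and dimensions at most $0$. By exactness, this amounts to showing that
$$\vartheta^*:\rH_c\big(B(\Psi[-s]\wedge Y)\big)\longrightarrow\rH_c\big(B(G\wedge Y)\big)$$
is zero.

Let $\Psi[-s]\to L$ be the projection onto the cells of dimension $0$. Thus $L$ is a finite sum of objects $G^m$ with $m\geq2$, and the fiber of the projection has cells of dimension at most $-1$. By Lemma \ref{lm:range}, the map $B(L\wedge Y)\to B(\Psi[-s]\wedge Y)$ is surjective on $\rH_c$. The composite $G\to\Psi[-s]\to L$ is divisible by $p$, by Lemma \ref{lm:maps}(2). It therefore induces zero on mod $p$ homology, and $\vartheta^*=0$.
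\end{proof}

\subsection{Proof of Theorem \ref{tm:dichotomy}}
Let $E$ be bounded below, and suppose that $\HA_n(E;\F_p)_{-1}=0$ for all $n>N$. Fix a finitely generated extension $F/k$. Let $B$ be the functor of Construction \ref{cons:B}, and put $A_w=B(G^w)$. By Lemma \ref{lm:sections}, the spectra $A_w$ are uniformly bounded below, and
\begin{equation}\label{eq:bound}
\rH_n(A_w)=0\qquad\text{for all } n>N \text{ and } w\geq1.
\end{equation}
We will show that $\rH_*(A_1)=0$. Since $F$ is arbitrary, Lemma \ref{lm:sections} and Theorem \ref{tm:morel}(2) will then give $\HA_n(E;\F_p)_{-1}=0$ for all $n$, which proves the theorem.

\begin{lm}\label{lm:step1}
For all sufficiently large $w$, the map $\eta^*:A_w\to A_{w+1}$ is an isomorphism on homology.
\end{lm}

\begin{proof}
Put $B'(Y)=B(Y\wedge Z)$. Then $B'(G^w)$ is the fiber of $\eta^*:A_{w+1}\to A_{w+2}$, so we must show that $\rH_*(B'(G^w))=0$ for large $w$. These groups lie in a fixed finite interval of degrees, with upper end $N$.

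Suppose they are nonzero for infinitely many $w$. Let $c$ be the least integer such that $\rH_c(B'(G^w))\neq0$ for infinitely many $w$. For all large $m$, the homology of $B'(G^m)$ is then concentrated in degrees $[c,N]$. Fix $j>N-c$. Choose $w$ so large that this concentration holds for all $m\geq w$, and such that $A'=B'(G^{2j+w})$ has $\rH_c(A')\neq0$.

Smash the maps of Lemma \ref{lm:R} with $G^w$ and apply $B$. We obtain
$$A'\longrightarrow C^{\wedge2j}\wedge A'\longrightarrow B'(R^{\wedge j}\wedge G^w)\longrightarrow B'(P^{\wedge2j}\wedge G^w),$$
where the first map is the inclusion of the bottom cell. The composite is induced by $\rho^{\wedge 2j}$, so it is injective on $\rH_c$ by Lemma \ref{lm:bottom}. Hence there is a class
$$x\in\rH^c\big(B'(R^{\wedge j}\wedge G^w)\big)$$
whose restriction to $A'$ is nonzero. By Lemma \ref{lm:cartan}, $\cP^{2j}x\neq0$. This class has degree $c+2jd$.

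On the other hand, the cells of $R^{\wedge j}\wedge G^w$ have weights at least $w$ and dimensions in $[-j(2d-1),0]$. By Lemma \ref{lm:range},
$$c+2jd\leq N+j(2d-1).$$
This says that $j\leq N-c$, contrary to the choice of $j$.
\end{proof}

\begin{lm}\label{lm:step2}
For all sufficiently large $w$, we have $\rH_*(A_w)=0$.
\end{lm}

\begin{proof}
Let $w\geq 1$ be such that $\eta^*:A_m\to A_{m+1}$ is a homology isomorphism for all $m\geq w$. If $p$ is odd, the relation $2\eta=0$ shows that these isomorphisms are zero, and we are done.

Suppose $p=2$ and $\rH_*(A_w)\neq 0$. Let $c$ be the lowest degree in which this homology is nonzero, and fix $j>N-c$. By Proposition \ref{pr:carry}(2), the map $\eta^j:G^{w+j}\to G^w$ extends over $M^{\wedge j}\wedge G^{w+j}$. Applying $B$ and taking the adjoint gives a map
$$M^{\wedge j}\wedge A_w\longrightarrow A_{w+j}$$
whose restriction to $A_w$ is the homology isomorphism $(\eta^j)^*$. By Lemma \ref{lm:cartan}, $\Sq^j$ is nonzero on $\rH^c(A_{w+j})$. Since $c+j>N$, this contradicts \eqref{eq:bound}.
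\end{proof}

\begin{lm}\label{lm:step3}
For all $w\geq1$, we have $\rH_*(A_w)=0$.
\end{lm}

\begin{proof}
If not, Lemma \ref{lm:step2} provides a largest $w\geq1$ with $\rH_*(A_w)\neq0$. The cells of $\Psi\wedge G^{w-1}$ have weights greater than $w$, so $B(\Psi\wedge G^{w-1})$ has no homology. The composite
$$A_w\longrightarrow C\wedge A_w\xrightarrow{\ \lambda^*\ }B(P\wedge G^{w-1}),$$
which is induced by $\rho$, is therefore a homology isomorphism.

Let $x_0$ be a nonzero class of lowest degree in $\rH^*(A_w)$, and let $x$ be the corresponding class in $\rH^*(B(P\wedge G^{w-1}))$. By \eqref{eq:bound} there is a largest $i\geq 0$ with $\cP^ix_0\neq0$. By Lemma \ref{lm:cartan}, $x$ pulls back to $1\otimes x_0$ on $C\wedge A_w$. The Cartan formula gives
$$\cP^{i+1}(1\otimes x_0)=\cP^1(1)\otimes\cP^ix_0\neq0.$$
Thus $\cP^{i+1}x\neq0$, and so $\cP^{i+1}x_0\neq0$. This contradicts the choice of $i$.
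\end{proof}

The case $w=1$ of Lemma \ref{lm:step3} completes the proof of Theorem \ref{tm:dichotomy}. \qed

\section{The $\Aone$-homology of smooth varieties}\label{sec:varieties}

In this section $k$ is any perfect field. We begin with a criterion that does not require properness.

\begin{pr}\label{pr:criterion}
Let $X$ be a smooth $k$-scheme. Suppose there are a morphism $g:\PP^1_{\bar k}\to X_{\bar k}$ and a line bundle $\mathcal{L}$ on $X_{\bar k}$ with $\deg g^*\mathcal{L}\neq0$. Then for every prime $p$, the sheaf $\HA_n(X;\F_p)$ is nonzero for infinitely many $n$.
\end{pr}

\begin{proof}
By Section \ref{ss:field} we may assume $k=\bar k$. Let $E=\Sigma^\infty X_+$ and $A=\map(G,E)$. The class of $\mathcal{L}$ in $\rH^1(X;\Gm)$ is a map $E\to H\Gm[1]$. It induces a homomorphism
$$\pi_1A\longrightarrow[G,H\Gm]=\Z.$$
The object $G[1]\simeq\Sigma^\infty\PP^1$ is a summand of $\Sigma^\infty\PP^1_+$, so $g$ defines an element of $\pi_1A$. The image of this element is $\pm\deg g^*\mathcal{L}$. Hence $\pi_1A$ has a quotient isomorphic to $\Z$, and $A/p\neq0$ for every $p$.

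Since $A$ is connective, the Hurewicz theorem gives $\rH_*(A;\F_p)\neq0$. By Lemma \ref{lm:sections}, some $\HA_n(X;\F_p)_{-1}$ is nonzero. Now apply Theorem \ref{tm:dichotomy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:proper}]
Suppose first that $g:\PP^1_{\bar k}\to X_{\bar k}$ is nonconstant, with image $\Gamma$. Choose an affine open subset of $X_{\bar k}$ meeting $\Gamma$, and a function on it that vanishes at some point of $\Gamma$ but not identically on $\Gamma$. The closure of its divisor of zeros is an effective divisor $D$ that meets $\Gamma$ and does not contain it. As $X$ is smooth, $D$ is Cartier, and $\deg g^*\mathcal{O}(D)>0$. Proposition \ref{pr:criterion} gives the statement with $\F_p$ coefficients. The integral statement follows from the exact sequences
$$\HA_n(X)\longrightarrow\HA_n(X;\F_p)\longrightarrow\HA_{n-1}(X).$$

Now suppose that $X_{\bar k}$ contains no rational curve. By spreading out and specializing, $X$ acquires none over any field extension. We use the following extension theorem: if a proper scheme over a regular integral noetherian base has no rational curves in its geometric fibers, then every rational section extends to a section \cite[Proposition 6.2]{GLL}. It shows that $X(U)=X(k(U))$ for every smooth connected $U$. Moreover $X(U\times\Aone)=X(U)$, since a morphism from the affine line over $k(U)$ to $X$ extends to the projective line and is therefore constant.

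Let $\mathbf{F}(U)$ be the direct sum of the groups $\Z[X(U_i)]$ over the connected components $U_i$ of $U$. The presheaf $\mathbf{F}$ is $\Aone$-invariant, and it takes dense open immersions to isomorphisms. Consider an elementary Nisnevich square with connected base. Either two parallel sides of it are dense open immersions, or the open subscheme is empty and the \'etale map is an isomorphism. In both cases $\mathbf{F}$ takes it to a homotopy cartesian square of chain complexes. So $\mathbf{F}$, placed in degree $0$, is $\Aone$-local. It has the same stalks as the free abelian presheaf on $X$. Therefore $\HA_0(X)=\mathbf{F}$ and $\HA_n(X)=0$ for $n>0$.
\end{proof}

For curves we can also dispense with properness.

\begin{co}
Let $X$ be a smooth connected curve over an algebraically closed field. If $X$ is the affine line or a projective curve of positive genus, then $\HA_n(X)=0$ for all $n>0$. In every other case, $\HA_n(X)\neq0$ for all $n\geq3$.
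\end{co}

\begin{proof}
The first statement follows from $\Aone$-invariance and Theorem \ref{tm:proper}. The case $X=\PP^1$ is in Theorem \ref{tm:spheres}. In the remaining cases, $X$ is obtained by removing $r\geq1$ points from a curve $X'$ which is the affine line or is projective of positive genus. Homotopy purity gives a cofiber sequence
$$\Sigma^\infty X_+\longrightarrow\Sigma^\infty X'_+\longrightarrow G[1]^{\oplus r}.$$
Since $X'$ has no homology in positive degrees, $\HA_n(X)\cong\HA_n(\Gm)^{\oplus r}$ for $n\geq1$. Theorem \ref{tm:spheres} finishes the proof.
\end{proof}

\begin{thebibliography}{BMMS86}

\bibitem[ABH]{ABH} A.~Asok, T.~Bachmann, and M.~J. Hopkins, \emph{On $\mathbb{P}^1$-stabilization in unstable motivic homotopy theory}, Ann. of Math., to appear, arXiv:2306.04631.

\bibitem[AH11]{AH} A.~Asok and C.~Haesemeyer, \emph{Stable $\mathbb{A}^1$-homotopy and $R$-equivalence}, J. Pure Appl. Algebra \textbf{215} (2011), 2469--2472.

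\bibitem[BMMS86]{BMMS} R.~R. Bruner, J.~P. May, J.~E. McClure, and M.~Steinberger, \emph{$H_\infty$ ring spectra and their applications}, Lecture Notes in Math. 1176, Springer, 1986.

\bibitem[DI10]{DI} D.~Dugger and D.~C. Isaksen, \emph{The motivic Adams spectral sequence}, Geom. Topol. \textbf{14} (2010), 967--1014.

\bibitem[GLL15]{GLL} O.~Gabber, Q.~Liu, and D.~Lorenzini, \emph{Hypersurfaces in projective schemes and a moving lemma}, Duke Math. J. \textbf{164} (2015), 1187--1270.

\bibitem[Hoy15]{Hoyois} M.~Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. \textbf{702} (2015), 173--226.

\bibitem[Lev10]{Levine} M.~Levine, \emph{Slices and transfers}, Doc. Math., Extra Volume: Andrei A. Suslin's Sixtieth Birthday (2010), 393--443.

\bibitem[Mac57]{MacLane} S.~Mac Lane, \emph{Homologie des anneaux et des modules}, Colloque de topologie alg\'ebrique (Louvain, 1956), 1957, 55--80.

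\bibitem[Mah79]{Mahowald} M.~Mahowald, \emph{Ring spectra which are Thom complexes}, Duke Math. J. \textbf{46} (1979), 549--559.

\bibitem[Mor04]{Morel04} F.~Morel, \emph{An introduction to $\mathbb{A}^1$-homotopy theory}, Contemporary developments in algebraic $K$-theory, ICTP Lect. Notes XV, 2004, 357--441.

\bibitem[Mor05]{Morel05} F.~Morel, \emph{The stable $\mathbb{A}^1$-connectivity theorems}, $K$-Theory \textbf{35} (2005), 1--68.

\bibitem[Mor12]{Morel12} F.~Morel, \emph{$\mathbb{A}^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.

\bibitem[Ser53]{Serre} J.-P. Serre, \emph{Cohomologie modulo $2$ des complexes d'Eilenberg--MacLane}, Comment. Math. Helv. \textbf{27} (1953), 198--232.

\bibitem[Tod63]{Toda} H.~Toda, \emph{Order of the identity class of a suspension space}, Ann. of Math. \textbf{78} (1963), 300--325.

\bibitem[Voe04]{Voevodsky} V.~Voevodsky, \emph{On the zero slice of the sphere spectrum}, Proc. Steklov Inst. Math. \textbf{246} (2004), 93--102.

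\bibitem[WW19]{WW} K.~Wickelgren and B.~Williams, \emph{The simplicial EHP sequence in $\mathbb{A}^1$-algebraic topology}, Geom. Topol. \textbf{23} (2019), 1691--1777.

\end{thebibliography}

\end{document}
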